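# Donaldson–Thomas invariants of abelian threefolds via Serre–Tate localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the reduced generalized Donaldson–Thomas invariant of an abelian threefold for every Chern character of positive discriminant, in arbitrary rank and with arbitrary divisibility. The answer is a finite sum of coefficients of the Jacobi form $\phi_{-2,1}$, with multiplicities coming from the minimal nilpotent orbit of $E_7$. The proof compares Kummer fibers of different moduli spaces through a common reduction modulo $p$. As an application we decide which of these classes are represented by semistable sheaves for every polarization.

## 1. Introduction.

Let $A$ be a complex abelian threefold with dual $\hat A$. The group $\mathbf G=A\times\hat A$ acts on sheaves by translation and tensor product. The *reduced Donaldson–Thomas invariant* $\mathrm{DT}(A,v)\in\mathbb Q$ of [Gu, OPT] is a virtual count of $\mathbf G$-orbits of semistable sheaves with Chern character $v=(r,v_1,v_2,v_3)$.

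We identify $H^4(A)$ with $H^2(\hat A)$ so that effective curves are nef. Put $\beta^\#=\beta^2/2$ and $\mathrm{Pf}\,\beta=\beta^3/6$, with products taken on $\hat A$. The *discriminant* is the integral quartic $\Delta$ given by
$$\beta_v=\tfrac12v_1^2-rv_2,\qquad r^2\Delta(v)=4\,\mathrm{Pf}\,\beta_v-\left(r^2v_3-rv_1v_2+\tfrac13v_1^3\right)^2 .$$
We call an integral Hodge class $v$ *positive* if $\Delta(v)>0$, $r\neq0$ and $\beta_v$ is ample.

For $v=(1,0,0,-n)$ the invariant is $n^{-6}$ times the virtual Euler characteristic of the generalized Kummer scheme $K_n(A)$. Its value $(-1)^{n-1}\sigma_2(n)/n$ was predicted by Gulbrandsen [Gu], proved by Shen [Sh], and refined by Morrison and Shen [MS]. Bryan, Oberdieck, Pandharipande and Yin [BOPY] conjectured a formula for all rank one classes $(1,0,-\beta,-n)$. Oberdieck and Shen [OS1, OS2] proved it for $\beta$ of type $(1,1,d)$ and $(0,0,d)$.

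In higher rank, Oberdieck, Piyaratne and Toda [OPT] proved invariance under autoequivalences when $\Delta\ge0$, and proposed extending the conjecture to primitive $v$. Hotchkiss and Perry [HP] proved deformation invariance in the absence of strictly semistable objects, and reduced particular classes to type $(1,1,d)$. In physics, classes with $\Delta>0$ are charges of $\frac18$-BPS black holes; see [MMS, Se, BKP] for predictions of a related index.

In this paper we determine the invariants of all classes with $\Delta>0$. Define $\mathsf a(m)$, which is zero unless $m\equiv0,3 \bmod 4$, by
$$\sum_{d,n}\mathsf a(4d-n^2)q^dy^n=-(y-2+y^{-1})\prod_{m\ge1}\frac{(1-yq^m)^2(1-y^{-1}q^m)^2}{(1-q^m)^4}.$$
Theorem 6.1 states that for every positive class
$$(-1)^{\Delta(v)}\,\mathrm{DT}(A,v)=\sum_{k\ge1}\frac{N_k(v)}{k}\,\mathsf a\!\left(\frac{\Delta(v)}{k^2}\right),\qquad N_k(v)=\sum_{g\mid v,\ g^2\mid k}g^4\,n_{k/g^2}(v/g).\tag{1.1}$$
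The integers $n_k(v)\ge0$ are defined in Section 4 and are invariant under $\mathrm{Spin}(12,\mathbb Z)$. Every orbit contains a class $v=(r,0,-\beta,-n)$. For such a class put $m=rn/k$. Then $n_k(v)=\sum\delta^2$, summed over all $\delta\ge1$ and $s\in\mathbb Q/\delta\mathbb Z$ such that $\delta$ divides each of
$$k^2;\quad kr,\ k\beta,\ kn;\quad r\beta,\ \beta^\#,\ ks,\ rn;\quad r(s-m),\ \frac{r\beta^\#}{k},\ s\beta,\ ns-\frac{\mathrm{Pf}\,\beta}{k};\quad s^2-ms+\frac{r\,\mathrm{Pf}\,\beta}{k^2}.\tag{1.2}$$

For $r=1$, formula (1.1) is the conjecture of [BOPY] in the range $\Delta>0$. For imprimitive $v$ we know of no earlier conjecture. For example, let $v=(1,0,-\beta,-n)$ be positive with $\beta$ of type $(1,1,d)$, and let $p$ be a prime not dividing $\Delta=4d-n^2$. Then
$$(-1)^{p\Delta}\,\mathrm{DT}(A,pv)=\mathsf a(p^4\Delta)+(p^{-1}+p+p^4)\,\mathsf a(p^2\Delta)+\Big(p^{-2}+1+\Big(\frac{-\Delta}{p}\Big)+p^2\Big)\mathsf a(\Delta).$$
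We do not treat $\Delta\le0$. However, for $v=(r,0,0,-n)$ formula (1.1) formally gives $(-1)^{rn-1}\sigma_2(r)\sigma_2(n)/rn$. This is the Kummer formula when $r=1$, and in general it is, up to sign, the wall-crossing term of [OPT, Theorem 1.3].

Our strategy is as follows. In Section 2 we express $\mathrm{DT}(A,v)$ through Kummer fibers of a space of pairs and prove deformation invariance. Section 3 upgrades this to invariance under $\mathrm{Spin}(12,\mathbb Z)$. Classes of different divisibility are never deformation equivalent over $\mathbb C$, but they occur on different lifts of one ordinary abelian threefold over $\overline{\mathbb F}_p$. In Section 5 we show that a character sum over these lifts localizes to the fixed locus of $\mu_p$, where the discriminant is smaller. The right side of (1.1) obeys the same recursion, by Section 4.

The closest precedent we know for the method is the work of Blomme and Carocci [BC]. They compare curve classes of different divisibility on abelian surfaces by a complex degeneration; see also [OP].

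## 2. Kummer fibers of spaces of pairs.

### 2.1. Reduced invariants.

The lattice $H_1(\mathbf G)=H_1(A)\oplus H^1(A)$ acts on $H^*(A)$ by contraction and cup product. This makes $\mathbb S=H^{ev}(A,\mathbb Z)$ a half-spin module for the split group $\Gamma=\mathrm{Spin}(12,\mathbb Z)$. The group is generated by the operators $e^D$ for $D\in H^2$ and $\Psi_\zeta=\exp\iota_\zeta$ for $\zeta\in H_2$. The Fourier–Mukai transform $\Phi$ exchanges these two families.

We use the following facts from [I, OPT].

- The quartic $\Delta$ is invariant. If $\Delta(v)>0$, the stabilizer of $v$ is a form of $\mathrm{SL}_6$ with noncompact real points.
- The annihilator in $H_1(\mathbf G)$ of a nonzero class has rank at most $6$, with equality only for pure spinors. It is zero if $\Delta\neq0$.
- A sum of two pure spinors has $\Delta\le0$.

The first homology of the connected stabilizer of a sheaf annihilates its Chern character. So stabilizers are finite when $\Delta\ne0$.

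Fix a polarization $h$, and let $M(v)$ be the coarse space of semistable sheaves. Work in the motivic Hall algebra of semistable sheaves with the reduced Hilbert polynomial of $v$, and write the class of the whole stack as $\exp(\epsilon)$. By Joyce's theorem $\eta_v=(\mathbb L-1)\epsilon_v$ is regular. A regular element, weighted by the Behrend function $\nu$ of the stack, pushes forward to a constructible function on the coarse space. By the Behrend function identities [JS, T] and the pointwise computation in [Br], products and Poisson brackets go to integer multiples of convolutions under $\oplus$.

Let $\varphi_v$ be the $\mathbf G$-invariant function attached to $\eta_v$. For $\Delta(v)\neq0$,
$$\mathrm{DT}(A,v)=\mathrm{DT}(A,-v)=-\int_{[M(v)/\mathbf G]}\varphi_v\,de .$$

**Theorem 2.1** ([OPT, Theorem 1.1 and Proposition 1.2])**.** *If $\Delta(v)>0$, then $\mathrm{DT}(A,v)$ is independent of $h$ and invariant under autoequivalences of $D^b(A)$.*

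### 2.2. Pairs.

Let $v$ be positive with $r\ge2$, and let $m\gg0$. A *pair* [JS] is a map $s:L\to E$ such that $L$ is a line bundle of class $-mh$, $E$ is semistable of class $v$, and $s$ factors through no proper subsheaf with the same reduced Hilbert polynomial.

Put $V=R\mathrm{Hom}(L,E)$. It lies in degree zero, and we write $\chi$ for its dimension. Let $I=[L\to E]$ and fix a line bundle $M$ of class $c_1(I)$. Let $P$ be the moduli space of pairs with $\det I\cong M$, and $P_L$ that of pairs with $L$ fixed. All moduli are rigidified by scalars.

**Lemma 2.2.** *In any family, also of mixed characteristic, in which $r-1$ is invertible, $P$ is projective over the base and étale over the moduli space of simple complexes with determinant $M$. Hence it has a quasi-smooth derived structure with self-dual relative tangent complex $\tau=R\mathrm{Hom}(I,I)_0[1]$.*

*Proof.* The stack of semistable sheaves is a quotient $[Q/\mathrm{GL}(V)]$ with projective GIT quotient [L]. By the Hilbert–Mumford criterion, $P_L$ is the relative GIT quotient of $Q\times V$ for the determinant character. Twisting gives a finite étale map $P\to P_L$.

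If $\mathbb T$ is the tangent complex of the derived stack of triples $(L,E,s)$, there is an exact triangle
$$\mathbb T\to R\mathrm{Hom}(I,I)[1]\to R\mathrm{Hom}(E,L)[2]=V^\vee[-1].\tag{2.1}$$
Thus $I$ is simple and has no negative self-extensions. The map from pairs to complexes is bijective on tangent spaces and injective on obstruction spaces, so it is étale. We pull back the derived structure [HT, STV]. ∎

Let $\alpha(I)=(\det\Phi(I),\det\Phi(I\otimes M))$. It takes values in a torsor $B$ under $A\times A$. The fibers of $\alpha:P\to B$ are our Kummer fibers.

**Lemma 2.3.** *Let $\hat A$ act on $L$ and $\mathbf G$ on $E$. For $m\gg0$, the map $(\det,\alpha)$ induces an isogeny $\hat A\times\mathbf G\to\hat A\times A\times A$.*

*Proof.* Write $v=e^{v_1/r}(r,0,-\beta,-n)$ over $\mathbb Q$. On first homology we must consider the classes
$$z=\ell\,e^{-mh}-e^{v_1/r}(\xi+m\,\iota_a)(r,0,-\beta,-n),\qquad \ell,\xi\in H^1,\ a\in H_1 .$$
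The kernel is given by $z_1=z_5=z_3\cdot c_1(M)=0$, where subscripts denote real degree. The first equation is $\ell=r\xi$. After division by $m^2$, the other two tend to $\xi h^2=0$ and $r\xi h^2=(\iota_a\beta)h$. Since $\beta$ and $h$ are ample, this limiting system is nonsingular. ∎

Let $d$ be the degree of this isogeny. Put $[P]=\{c(\tau)^{-1}\cap c_F(P)\}_6$, where $c_F$ is Fulton's class. By Siebert's formula [Si], $[P]$ is the virtual class of any perfect obstruction theory with tangent class $\tau+\mathcal O^6$.

**Proposition 2.4.** $\alpha_*[P]=(-1)^{\chi-1}\chi\,d\cdot\mathrm{DT}(A,v)\,[B]$.

*Proof.* Embed $P$ in a smooth variety $U$. The obstruction cone $C\subset\Omega_U|_P$ of the symmetric theory satisfies $c(\Omega_U)\cap s(C)=c(\tau)^{-1}\cap c_F(P)$. By [B], $[C]$ is the characteristic cycle of $\nu_P$. Hence $[P]$ is the six-dimensional part of the Chern–MacPherson class of $\nu_P$. By functoriality, $\alpha_*[P]$ is $[B]$ times the $\nu_P$-weighted Euler characteristic of a general fiber. Moreover $\nu_P=(-1)^\chi\nu$, because $P_L$ is smooth of relative dimension $\chi$ over the stack.

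Every map $L\to E$ generates a unique subobject with which it forms a pair. Therefore
$$\sum[P_L]=\exp(\epsilon+\delta)\exp(-\epsilon),\qquad \delta=\sum_w[\mathbb P^{\chi(L,w)-1}]\,\eta_w .$$
Only classes $w$ of direct summands of semistable sheaves of class $v$ matter here, and for these the higher cohomology vanishes.

The function $Y(t)=\exp(t\epsilon+t\delta)\exp(-t\epsilon)$ satisfies $Y'=Y\cdot e^{t\,\mathrm{ad}\,\epsilon}\delta$. So the class of $P_L$ is $\delta_v$ plus a combination of products and brackets of at least two $\eta_w$. It pushes forward to $\chi\varphi_v$ plus a combination of convolutions $\varphi_{w_1}*\dots*\varphi_{w_l}$ with $l\ge2$. The first term gives the stated value.

Each convolution comes from a function on $\mathrm{Pic}\times\prod M(w_i)$ invariant under $\hat A\times\mathbf G^l$. Orbits in $M(w_i)$ have dimension at least $3$, with equality only if $w_i$ is pure. Since $v$ is not a sum of two pure spinors, all orbits of $\hat A\times\mathbf G^l$ have dimension greater than $9$. So an abelian variety acts on the fiber of $(\det,\alpha)$ without fixed points, and the integral vanishes. ∎

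The proof applies to any additive $\alpha$ for which $(\det,\alpha)$ induces an isogeny.

### 2.3. Deformation invariance.

**Theorem 2.5.** *For positive $v$, the number $\mathrm{DT}(A,v)$ is constant in polarized families in which $v$ remains a Hodge class.*

*Proof.* For $r=1$ there are no strictly semistable sheaves, and this is in [HP]. Let $r\ge2$ and let the base be a smooth affine curve.

The derived space of pairs with fixed $L$ has tangent complex $\tau_1=R\mathrm{Hom}(I,E)$, with $H^1(\tau_1)=\mathrm{Ext}^2(E,E)$. By (2.1), $\tau$ is the cone of a map $V^\vee[-2]\to\tau_1$. The traces of $E$ and $\Phi(E)$ give a map
$$\tau_1\to\big(H^2(\mathcal O_A)\oplus H^2(\mathcal O_{\hat A})\big)[-1].$$
It is surjective on $H^1$, being dual to the injection $\mathrm{Lie}\,\mathbf G\to\mathrm{Ext}^1(E,E)$. It kills obstructions, because the relevant relative Picard schemes are smooth. So its fiber $\tau_2$ is again an obstruction theory.

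Choose a torsor $J\to P_L$ under a vector bundle with $J$ affine. Over $J$ the map $V^\vee[-2]\to\tau_1$ lifts to $\tau_2$. The cone $\tau_3$ has amplitude $[0,1]$ and class $\tau+\mathcal O^6$. The map $\tau_2\to\tau_3$ is bijective on $H^0$ and injective on $H^1$ at every point. Hence the pulled-back intrinsic normal cone embeds in $h^1/h^0(\tau_3)$.

Since $J$ and $P_L$ have the same Chow groups, we obtain a relative virtual class. Its pullback to $P$ restricts to $[P_t]$ on every fiber. Now apply Proposition 2.4. ∎

## 3. Spin invariance.

Fix an oriented lattice $H_1\cong\mathbb Z^6$, and let $v\in\mathbb S$ have $\Delta(v)>0$ and $r\ne0$. Then $\mathrm{Pf}\,\beta_v>0$, so the complex structures making $\beta_v$ ample form a Siegel space $\mathfrak h$.

Call $v$ *realizable* if $v_1$, and hence $v$, is a Hodge class at some point of $\mathfrak h$. This means that $\beta_v\circ v_1\in\mathrm{End}(H_1)$ is diagonalizable over $\mathbb R$. The Hodge locus is then a product of Siegel spaces. By Theorem 2.5,
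$$f(v)=(-1)^{\Delta(v)}\mathrm{DT}(A,v)$$
does not depend on the point chosen. Call $v$, or $v_1$, *regular* if $\beta_v\circ v_1$ has three distinct real eigenvalues.

**Lemma 3.1.** *A Hodge class $v$ with $rv_3\neq0$ is positive if and only if $\Phi v$ is positive.*

*Proof.* Suppose $v$ is positive. Diagonalize $\beta_v$ and $v_1$ simultaneously over $\mathbb R$, and let $a_i,b_i$ be the entries of $v_1,v_2$. The entries of $\beta_v$ and $\beta_{\Phi v}$ have the same signs, because
$$4(a_ja_k-rb_i)(b_jb_k-v_3a_i)=\Delta(v)+(rv_3+a_ib_i-a_jb_j-a_kb_k)^2>0 .$$
The converse is symmetric. ∎

**Lemma 3.2.** *(a) If $v$ and $e^Dv$ are realizable, then $f(e^Dv)=f(v)$. (b) If $v$ and $\Psi_\zeta v$ are realizable and $v_3\neq0$, then $f(\Psi_\zeta v)=f(v)$.*

*Proof.* (a) All classes $e^Dv$ have the same $\beta_v$. For real two-forms write $C\sim C'$ if both are of type $(1,1)$ at a common point of $\mathfrak h$. By Theorem 2.1 it suffices to join any two realizable elements of the coset $v_1+rH^2$ by a $\sim$-chain inside the coset.

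First let $C$ be realizable. The operator $\beta_v\circ C$ splits $H_1\otimes\mathbb Q$ into symplectic spaces over totally real fields. Choosing symplectic bases gives a point of the Hodge locus whose complex structure is a rational matrix. There the Picard number is $9$, so $C$ is related to a regular element of the coset.

The regular forms make up a connected open cone $R$. Let $\Omega\subset R\times R$ be the set of pairs whose Hodge loci meet transversally somewhere. It is open and stable under positive scaling of each factor.

Every $C\in R$ has a partner in $\Omega$. To see this, take a point of its Hodge locus and write $C$ as a diagonal Hermitian matrix. The tangent space to the locus consists of the diagonal matrices $\kappa$. A second Hermitian matrix $C'$ imposes the equations $\kappa_iC'_{ij}=\kappa_jC'_{ji}$, with determinant
$$\pm\left(C'_{12}C'_{23}C'_{31}-C'_{21}C'_{32}C'_{13}\right).\tag{3.1}$$
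This is nonzero for general $C'$.

The classes of the equivalence relation generated by $\Omega$ are therefore open, so there is only one. Given an $\Omega$-chain between two regular elements of the coset, replace each interior term by an element of the coset close to a large multiple of it.

(b) Apply the same construction to $\Phi v$ on the dual torus. The interior terms vary in open cones, so we may choose them such that the corresponding classes $\Psi_{\zeta'}v$ have nonzero rank. Lemma 3.1 makes these classes realizable, and Theorem 2.1 applies to each step. ∎

**Theorem 3.3.** *The function $f$ extends to a $\Gamma$-invariant function on $\{v\in\mathbb S:\Delta(v)>0\}$.*

*Proof.* For $r\neq0$ put $f(v)=f(e^Dv)$, where $e^Dv$ is regular. This is well defined by Lemma 3.2(a).

*Step 1.* Let $\zeta$ be a multiple of $x\wedge y$, where $x,y$ are part of a basis, and put $w=\Psi_\zeta v$. Assume that $v$ and $w$ have nonzero rank and that $\beta_v^\#(x,y)\ne0$. We claim that $f(w)=f(v)$.

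Let $U=\langle x,y\rangle^\perp\subset H^1$. The forms $\beta_v$ and $\beta_w$ have the same nondegenerate restriction to $U$. For $D\in\Lambda^2U$ the operator $e^D$ commutes with $\Psi_\zeta$, and $\beta_v\circ D$ and $\beta_w\circ D$ have the same eigenvalues. So $e^Dv$ and $e^Dw$ are both regular for large $D$ in an open cone of $\Lambda^2U$.

If $(e^Dv)_3$ vanishes identically in $D$, then $\iota_\zeta v=0$ and $w=v$. Otherwise Lemma 3.2(b) gives $f(e^Dw)=f(e^Dv)$.

*Step 2.* Choose a basis with $\beta_v^\#(x_i,x_j)\neq0$ for all $i\ne j$. Applying Step 1 to the fifteen coordinates in turn gives $f(\Psi_{\zeta'} v)=f(v)$ for $\zeta'$ outside a hypersurface. The same holds for $\Psi_\zeta v$ in place of $v$, if its rank is nonzero. Choosing a general $\zeta'$ we get $f(\Psi_\zeta v)=f(v)$ whenever both ranks are nonzero.

*Step 3.* For $r=0$ put $f(v)=f(\Psi_\zeta v)$ with $\zeta$ general. Then $f$ is invariant under every $\Psi_\zeta$.

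It remains to treat $e^D$ for $r=0$, where $D=a\wedge b$ and $a,b$ are part of a basis. This operator commutes with $\Psi_\zeta$ for $\zeta\in\Lambda^2\langle a,b\rangle^\perp$. If one such $\Psi_\zeta v$ has nonzero rank, we are reduced to that case. Otherwise $D\wedge v=0$. ∎

**Lemma 3.4** (cf. [Kr])**.** *Every $\Gamma$-orbit with $\Delta>0$ contains a class $r\,(1,0,-\beta,-n)$, where $\beta$ is diagonal with positive entries $d_1\mid d_2\mid d_3$.*

*Proof.* Take a class of least positive rank $r$ in the orbit. The Weyl group moves any coordinate to the rank position, with either sign. Reducing $v_1$ modulo $r$ by some $e^D$ therefore shows $r\mid v_1$, and we may assume $v_1=0$.

For decomposable $\zeta$ the class $\Psi_\zeta v$ again has rank $r$. This gives $r\mid v_2$. Applying the same conclusion to $\Psi_\zeta v$ gives $r\mid v_3$. Finally diagonalize by $\mathrm{SL}_6(\mathbb Z)$. ∎

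## 4. The multiplicities.

### 4.1. Definition.

Let $\mathfrak g$ be the Chevalley $\mathbb Z$-form of simply connected $E_7$, and let $(\mathsf E,\mathsf H,\mathsf F)$ be the $\mathfrak{sl}_2$-triple of the highest root. The element $\mathsf H$ grades $\mathfrak g$ in degrees $-2,\dots,2$. The centralizer of the triple is $\mathrm{Spin}(12)$, and $\mathfrak g_1=\mathbb S$. Put
$$X_{k,b}(v)=k^{-\mathsf H}\exp\!\big(v+\tfrac{kb}{2}\mathsf E\big)\cdot\mathsf F,\qquad n_k(v)=\sum_{\delta\ge1}\delta^2\,\#\{b\in\mathbb Z/2\delta:\ X_{k,b}(v)\in\delta\mathfrak g\}.$$
The extreme components of $X_{k,b}(v)$ are $k^2\mathsf F$ and $-\frac14(b^2+\Delta/k^2)\mathsf E$. Clearly $n_k$ is $\Gamma$-invariant. We only use those $k$ for which $\mathsf a(\Delta/k^2)\neq0$. Let $F(v)$ denote the right side of (1.1).

**Lemma 4.1.** *For $v=(r,0,-\beta,-n)$, the coordinates of $X_{k,b}(v)$ are, up to sign, the entries of (1.2) with $s=(m\pm b)/2$.*

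*Proof.* Factor the exponential as $\exp(r,0,0,0)\exp((0,0,-\beta,-n)\pm ks\mathsf E)$. The second factor lies in an abelian subgroup. It sends $\mathsf F$ to the element with graded components
$$1;\quad(\beta,n);\quad(\beta^\#,ks);\quad(ks\beta,\ ksn-\mathrm{Pf}\,\beta);\quad k^2s^2$$
up to sign. The first factor is a single root element. Applying it and then $k^{-\mathsf H}$ gives (1.2). The relative signs are fixed by the top component stated above. ∎

### 4.2. A local relation.

Fix a prime $p$, and extend scalars to $\mathbb Z_p$. Let $\sigma_j(X)$ be the sum of $\delta^j$ over the powers $\delta\geq1$ of $p$ dividing $X$. It is zero if $X$ is not integral. The $p$-factor of $n_k(v)$ is
$$U_k(v)=\int_{\mathbb Q_p}\sigma_3\big(X_{k,2t}(v)\big)\,dt .$$
This also makes sense for nonintegral $v$. Throughout, $\Delta/k^2\in\mathbb Z_p$.

**Lemma 4.2.** *Let $w=(r,w_1,w_2,w_3)\in\mathbb S\otimes\mathbb Q_p$, with $1/r$ and $w_1/r$ integral. Then*
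$$U_k(w)=|r|^{-1}\sigma_2\big(kr,\ \beta_w,\ \beta_w^\#/kr,\ \mathrm{Pf}\,\beta_w/(kr)^2\big).$$

*Proof.* We may assume $w_1=0$. Write the four arguments as $k',\beta',\gamma,c$. Five of the entries of (1.2) are $k',\beta',\gamma$, $r(s-m)$ and $s(s-m)+c$. Also $\Delta/k^2=4c-m^2$.

It follows that $\delta$ divides these five entries if and only if $\delta$ divides $k',\beta',\gamma,c$ and $s-m\in(\delta/r)\mathbb Z_p$. In that case $m$ and $s$ are integral, and the remaining entries are multiples of $k'$ or integral combinations of the coordinates of $\beta'$. The admissible $s$ have volume $1/(\delta|r|)$. ∎

In particular, if $|r|\ge p$ and $w_1$ is integral, then
$$U_k(w)=p^{-1}U_{k/p}(pr,\ w_1,\ w_2/p,\ w_3/p^2),\tag{4.1}$$
and both sides vanish unless $w_2/p$ is integral.

Now choose a Lagrangian splitting $H_1(\mathbf G,\mathbb Z_p)=T\oplus T^\vee$ for which
$$\mathbb S\otimes\mathbb Z_p=T^\vee\oplus\Lambda^3T^\vee\oplus\Lambda^5T^\vee,\qquad\Lambda^5T^\vee=T .$$
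The grading of these three summands by $-1,0,1$ extends to $\mathfrak g=\mathfrak g^{-1}\oplus\mathfrak g^0\oplus\mathfrak g^1$. Here $\mathfrak g^0$ is a Levi subalgebra of type $E_6$. Let $\psi$ be a character of $\mathbb Q_p$ with kernel $\mathbb Z_p$.

**Lemma 4.3** (cf. [KP])**.** *For $v\in\Lambda^3T^\vee_{\mathbb Q_p}$, the Fourier transform of $y\mapsto U_k(v+y)$ on $T^\vee_{\mathbb Q_p}$ is $x\mapsto U_k(v+x)$ on $T_{\mathbb Q_p}$.*

*Proof.* Fix $t$. Use the Iwasawa decomposition in $E_6$ to write $k^{-\mathsf H}\exp(v+kt\mathsf E)=\gamma q$, with $\gamma\in E_6(\mathbb Z_p)$ and $q\mathsf F=c\mathsf F$. We may take $c$ to be a power of $p$.

The element $q$ preserves $[\mathfrak g^{\pm1},\mathsf F]$. These spaces are copies of $T_{\mathbb Q_p}$ and $T^\vee_{\mathbb Q_p}$, and we call the induced maps $q_\pm$. Then
$$\sigma_3(X_{k,2t}(v+y))=\sigma_3(c,q_-y),\qquad \sigma_3(X_{k,2t}(v+x))=\sigma_3(c,q_+x).$$
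The Lie bracket gives $\langle q_+x,q_-y\rangle=c\langle x,y\rangle$. Also $\det q_\pm=c^3$, since both sides are characters of a maximal parabolic of $E_6$ and they agree on $\mathsf H$.

So the indicator function of $\{y:\delta\mid q_-y\}$ transforms to $c^3\delta^{-6}$ times that of $\{x:(c/\delta)\mid q_+x\}$. Multiply by $\delta^3$, sum over $\delta\mid c$, and integrate over $t$. ∎

Let $x_i$ and $y_i$ be dual bases of $T$ and $T^\vee$. For $w\in\mathbb S\otimes\mathbb Q_p$, let $w'$ be obtained by dividing by $p$ all monomials containing $y_1$. Then $\Delta(w')=\Delta(w)/p^2$. Let $N_k^{(p)}$ be the $p$-factor of $N_k$, extended by zero to nonintegral classes.

**Proposition 4.4.** *Let $v\in\Lambda^3T^\vee$ and $x=x_1/N$, where $N\ge p$ is a power of $p$. Then*
$$\int_{T^\vee}N^{(p)}_k(v+y)\,\psi\langle x,y\rangle\,dy=\int_{T^\vee}N^{(p)}_{k/p}\big((v+y)'\big)\,\psi\langle x,y\rangle\,dy .$$

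*Proof.* For integral $v$ put
$$G_k(v;x)=\int_{T^\vee}U_k(v+y)\psi\langle x,y\rangle\,dy=\int_{x+T}U_k(v+z)\,dz ,$$
and put $G_k=0$ otherwise. The two sides of the proposition are
$$\sum_g g^{-2}G_{k/g^2}(v/g;gx)\qquad\text{and}\qquad p^{-1}\sum_gg^{-2}G_{k/pg^2}(v'/g;pgx),\tag{4.2}$$
summed over the powers $g$ of $p$.

Apply (4.1), taking the $x_1$-coordinate as the rank. For $z\in x+T$ we get
$$U_k(v+z)=p^{-1}U_{k/p}\big(v'+(pz_1,z_2,\dots,z_6)\big),$$
which vanishes unless $v'$ is integral. The grading shows that $U_k(v+z)$ is unchanged when $z$ is multiplied by a unit. Hence for $N\ge p^2$,
$$G_k(v;x)=p^{-1}G_{k/p}(v';px).\tag{4.3}$$

For $N=p$ we obtain instead $p^{-1}$ times the mean of $U_{k/p}(v'+z)$ over $z\in T$ with $|z_1|=1$. Suppose $v'$ is integral. By Lemma 4.3 this mean is $G_{k/p}(v';0)$ minus the mean of $U_{k/p}(v'+y)$, taken over the $y$ whose first coordinate has norm $p$ and whose other coordinates are integral.

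Apply (4.1) to the latter, now taking the $y_1$-coordinate as the rank. This turns $v'$ into $v/p$ and the first coordinate of $y$ into a unit. We find
$$G_k(v;x)=p^{-1}G_{k/p}(v';0)-p^{-2}G_{k/p^2}(v/p;0)+p^{-2}G_{k/p^2}(v/p;x).\tag{4.4}$$
If $v'$ is not integral, every term of (4.4) vanishes.

By (4.3), the terms of (4.2) with $g<N/p$ agree. Iterating (4.4) shows that the sums over $g\ge N/p$ agree. ∎

## 5. Localization in mixed characteristic.

### 5.1. The recursion.

Let $\mathbb F=\overline{\mathbb F}_p$ and $W=W(\mathbb F)$, and embed an algebraic closure of $W[1/p]$ in $\mathbb C$. Let $A_0$ be the cube of an ordinary elliptic curve defined over $\mathbb F_p$, and let $A$ be its canonical lift.

Then $H_1(A,\mathbb Z_p)=T_c\oplus T_e$ splits into connected and étale parts. We apply Section 4.2 with $T=T_c\oplus T_e^\vee$. Hodge classes on $A$ lie in $\Lambda^3T^\vee$.

Let $v$ be a positive class on $A$. Since $v$ has no annihilator, every $y\in T^\vee$ is a contraction $\kappa v$ with $\kappa\in\Lambda^2T_{\mathbb Q_p}$. Then $v+y=e^\kappa v$. By strong approximation, $\mathrm{Spin}(12,\mathbb Z[1/p])\,v$ contains integral classes which are $\mathrm{Spin}(12,\mathbb Z_p)$-equivalent to $v+y$. By strong approximation for the stabilizer, they form one $\Gamma$-orbit. This defines $f(v+y)$ and $F(v+y)$.

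**Theorem 5.1.** *Assume that $f=F$ in discriminant $\Delta(v)/p^2$. Then $(f-F)(v+y)$ is independent of $y\in T^\vee$.*

The proof occupies the rest of this section. We show that for every $x\in T_{\mathbb Q_p}/T$ of order $N>1$, the Fourier coefficient at $x$ vanishes. The function is periodic under $\Lambda^2T\cdot v$, so we may assume that the contraction $\iota_xv$ is integral.

The operators $e^D$ and $\Psi_\zeta$ with $D\in\mathrm{NS}(A)$ and $\zeta\in\mathrm{NS}(\hat A)$ generate a dense subgroup of $\mathrm{SL}(T)$. This subgroup preserves positivity of classes of nonzero rank. Indeed, Lemma 3.1 holds for real classes, and a small real perturbation makes all intermediate ranks and top components nonzero. Using this subgroup and $v\mapsto-v$, we arrange the following.

1. $x=x_1/N$, where $x_1\in T_c$ is a generator for the first elliptic factor.
2. $r>0$ and $p\mid r$.
3. For an ample class $h$, the map $\kappa\mapsto(\kappa v_1,\kappa v_2,\kappa h)$ is injective on $\mathfrak n=\mathrm{Hom}(T_e,T_c)$.

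For (2), the rank is the value of the three-form $v$ on $T_e^\vee$. Any three-form on the five-dimensional space $T/(p,x_1)$ vanishes on some three-plane.

For (3), after extension of scalars $\mathfrak n$ is the tangent space to the deformations of $A$. Make $v$ regular by some $e^D$ with $N\mid D$, and use (3.1) with $h$ general.

Write $\mu_p$ for the subgroup in the direction $x_1$. The class $w'$ of Section 4.2 is the class on the quotient by $\mu_p$ that pulls back to $w$.

### 5.2. The family.

We recall Serre–Tate theory [Ka]. The deformation space of $A_0$ over $W$ is a formal torus with cocharacter group $\mathfrak n$. A torsion point $\kappa\in\mathfrak n\otimes\mathbb Q_p/\mathbb Z_p$ gives an abelian variety $A_\kappa$ isogenous to $A$, whose lattice differs from that of $A$ by $e^{-\kappa}$ at $p$.

A line bundle of class $c$ lifts exactly over the kernel of the homomorphism of formal tori induced by $\kappa\mapsto\kappa c$. This gives three equations. Along a small extension, their values form the obstruction class in $H^2(\mathcal O)$.

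For the homomorphism $\phi_c$ these statements follow from Katz's lifting criterion and his computation of the Kodaira–Spencer map. They pass to line bundles because $\Lambda^2H^1(\mathcal O)\to H^1(\mathcal O)^{\otimes2}$ is injective in every characteristic.

Take $c_1(L)=-mh$ with $m\gg0$ divisible by $N$. Let $S$ be the six-dimensional subtorus with cocharacter group $\mathfrak n_S=\{\kappa:\kappa\,c_1(I)=0\}$. Since $-c_1(I)$ is ample, the family algebraizes over $S\cong\mathrm{Spec}\,W[[t_1,\dots,t_6]]$.

The subgroup $\mu_p$ lifts over $S$. Both $\phi_M$ and $\phi_L$ kill it on $A_0$, hence on any lift where they are defined. So $M$ and $L$ descend to the quotient by $\mu_p$. Fix a descent $M'$ of $M$ over $S$.

Let $X\to S$ be the derived scheme of pairs from Lemma 2.2, with its action of $\mu_p$. Its truncation lies over the subgroup $H\subset S$ where $L$ and $\det\Phi(I)$ lift. By (3), the six equations of $H$ are independent. So $H$ is finite and flat over $W$, and $\kappa\mapsto y=\kappa v$ is a bijection
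$$H(\mathbb C)\cong T^\vee/\mathfrak n_Sv .$$

Thus $X$ is projective and quasi-smooth over $W$, of virtual dimension $6$ and tangent class $\tau+\mathcal O^6$. Its complex fiber is $\coprod_{\kappa\in H(\mathbb C)}X_\kappa$. The truncation of $X_\kappa$ is the space $P$ for $A_\kappa$, where the class has type $v+y$.

Since $\iota_x\mathrm{ch}_2(I)$ is integral, it defines a character $u$ of $S$. The equation $u^N=1$ is the $x_1$-component of the three equations for $\det\Phi(I)$. The term $c_1(L)^2/2$ contributes trivially to $u|_H$, because $N\mid m$. With a suitable normalization of $\psi$ we therefore have $u(\kappa)=\psi\langle x,y\rangle$.

**Lemma 5.2.** *There is a $\mu_p$-invariant null-homotopy of $u^N-1$ on $X$. Over the closed point of $S$, the induced cosection of the obstruction sheaf is Serre dual to the vector field of a generator of $\mathrm{Lie}\,\mu_p$.*

*Proof.* Take the component containing $\det\Phi(I)$ of the derived relative Picard scheme of the dual family. Let $Y$ be its quotient by the smooth group $\mathrm{Pic}^0$. The truncation of $Y$ is the closed subscheme of $S$ given by the three lifting equations. So $Y$ is affine, and $u^N-1$ is null-homotopic on $Y$.

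A null-homotopy defines a functional $\lambda$ on $H^2(\hat A_0,\mathcal O)$. It sends the obstruction class of a small extension to the value of $u^N-1$. The three equations form a regular sequence, so these obstruction classes span. Hence $\lambda$ is the $x_1$-component. Its Serre dual is a multiple of
$$x_1\in T_c\otimes\mathbb F=H^1(\hat A_0,\mathcal O)=\mathrm{Lie}\,A_0 .$$

Now pull back along $\det\Phi:X\to Y$. On obstructions this map is the trace [STV]. The dual of the trace is the infinitesimal action of $\mathrm{Pic}^0(\hat A_0)$ on $\Phi(I)$, which is translation of $I$.

Finally replace the null-homotopy by its component of weight zero. The cosection is invariant, so it does not change. ∎

### 5.3. Localization.

Put $j_0=0$ if $p$ is odd, and $j_0=\chi/2+\Delta(v)/4\bmod2$ if $p=2$.

**Proposition 5.3.** *Let $\Theta$ be the $p$-th power of a $\mu_p$-equivariant line bundle on $X$. For $j\neq j_0$, the trace of $u$ on the weight $j$ part of $R\Gamma(X,\Theta)\otimes\mathbb C$ is zero.*

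*Proof.* By Lemma 5.2, $R\Gamma(X,\Theta)_j$ is a bounded coherent complex over the local ring $\Lambda=W[u]/(u^N-1)$. The trace of $u$ on a free $\Lambda$-module is zero. So it suffices to show that this complex is perfect, that is, that its derived tensor product with $\mathbb F$ is bounded.

Let $Z=X\otimes^L_\Lambda\mathbb F$. In characteristic $p$ the group $\mu_p$ acts on every local ring of $Z$. We show that for $i\gg0$ the sheaf $\pi_i\mathcal O_Z$ is supported on the fixed locus and has pure weight $j_0$. Since $\Theta$ has local generators of weight zero there, this proves the proposition.

At a closed point $z$, present $X\otimes^L_W\mathbb F$ by a minimal Koszul complex. It is given by a section $s$ of a free module over a complete regular local ring $R$, formally smooth over $S\otimes\mathbb F$. The null-homotopy is a section $\sigma$ of the dual module with $\langle\sigma,s\rangle=u^N-1$. In degrees above the rank, the homology of $\mathcal O_Z$ is that of the two-periodic complex
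$$\big(\Lambda^\bullet\otimes R/(u-1),\ \iota_s+\sigma\wedge\big).\tag{5.1}$$
If $z$ is not fixed, then $\sigma(z)\ne0$ by Lemma 5.2, and (5.1) is acyclic.

If $z$ is fixed, choose the presentation equivariantly. The vector field of $\mu_p$ is $\sum j_az_a\partial/\partial z_a$, where $j_a$ is the weight of the coordinate $z_a$. By Lemma 5.2 and self-duality, the components $\sigma^{mov}$ of nonzero weight form a system of normal coordinates to the fixed locus in $\mathrm{Spec}\,R$.

So $\sigma^{mov}\wedge$ is the Koszul differential of a regular sequence. The other terms of the differential do not raise the moving exterior degree. Hence (5.1) is quasi-isomorphic to a complex of weight zero on the fixed locus, tensored with $\det(\mathrm{Ob}^{mov}_z)^\vee$. It remains to find the weight of this line.

Write $I=\pi^*I'$, where $\pi:A_0\to A_0/\mu_p$, and write $\pi_*\mathcal O=\bigoplus\eta^j$. The weight $j$ part of $\tau$ has rank zero, since $\chi(I',I'\otimes\eta^j)=0$. Together with Serre duality this gives $\dim\mathrm{Ob}_j=\dim\mathrm{Ob}_{-j}$. For odd $p$ the weight is therefore $0$.

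For $p=2$ the weight is $\dim\mathrm{Ext}^1(I',I'\otimes\eta)$, and the lower Ext groups vanish. By Lemma 5.4 below the weight is
$$\Delta(\mathrm{ch}\,I')\equiv\Delta(v')+\chi/2=j_0 \pmod 2 .\qquad∎$$

*Proof of Theorem 5.1.* The map $\alpha$ extends to a map from $X$ to a product of derived Picard schemes. On these, the determinant of cohomology, taken after an ample twist and normalized at the origin, gives an ample line bundle. Pull it back to $X$, take the norm under $\mu_p$, and raise it to the $p$-th power. Call the result $\Theta$. Numerically it is pulled back from an ample class on $B$ whose degree is independent of $\kappa$.

Let $\zeta$ generate $\mu_p(\mathbb C)$. Applying Proposition 5.3 to the powers of $\Theta$ gives
$$\sum_\kappa u(\kappa)\,\chi\big(X_\kappa,(\Theta-1)^6\big)=\zeta^{-j_0}\sum_\kappa u(\kappa)\,\mathrm{tr}\big(\zeta\mid R\Gamma(X_\kappa,(\Theta-1)^6)\big).\tag{5.2}$$
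We evaluate both sides by the virtual Riemann–Roch and Lefschetz formulas [FG, To]. Each weight space of the virtual normal bundle has rank zero. So the terms on the left and right are the degrees of $c_1(\Theta)^6$ on $[X_\kappa]^{vir}$ and $[X_\kappa^\zeta]^{vir}$.

A fixed pair has $p$ descents to $A_\kappa/\mu_p$. Since $p\nmid r-1$, exactly one has determinant $M'$. Semistability and the pair condition are preserved in both directions, because the maximal destabilizing subsheaf and the subobject generated by $s$ are unique.

So the fixed locus is the space $P$ for $A_\kappa/\mu_p$ and the class $(v+y)'$, with tangent class $\tau+\mathcal O^6$. It is empty if this class is not integral. For this space $\chi$ becomes $\chi/p$. The isogeny induced by $(\det,\alpha\circ\pi^*)$ still has degree $d$, since the covolumes of its source and target are both multiplied by $p$.

Now insert Proposition 2.4 into (5.2). For odd $p$ no sign appears. For $p=2$ the relative sign is $(-1)^{j_0+\chi/2}=(-1)^{\Delta(v)/4}$, which is absorbed by the definition of $f$. Using the hypothesis in discriminant $\Delta(v)/p^2$, we obtain
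$$\int_{T^\vee}f(v+y)\,\psi\langle x,y\rangle\,dy=\frac1p\int_{T^\vee}F\big((v+y)'\big)\,\psi\langle x,y\rangle\,dy .$$
These isogenies do not change the factors of $N_k$ at primes other than $p$. So by Proposition 4.4 the same identity holds with $F$ on the left. ∎

### 5.4. The prime two.

**Lemma 5.4.** *Let $p=2$ and $A'=A_0/\mu_2$. For every perfect complex $G$ on $A'$,*
$$\mathsf s(G):=\sum_{i\le1}\dim\mathrm{Ext}^i(G,G\otimes\eta)\equiv\Delta(\mathrm{ch}\,G)\pmod2 .$$

*Proof. Step 1: $\mathsf s$ mod $2$ is constant in families.* Let $G$ be defined over $R=\mathbb F[[t]]$. The complex $C=R\mathrm{Hom}(G,G\otimes\eta)$ is the odd part of $R\mathrm{Hom}(\pi^*G,\pi^*G)$, and it is self-dual.

Split $C$ into free modules and two-term complexes. This shows that the jump of $\mathsf s$ is congruent to the number of cyclic summands of $H^2(C)_{tors}$. This module has a perfect linking pairing, so it suffices to prove that the pairing is alternating. That is, we need $\langle a,\partial a\rangle=0$ in $R/t^n$ for all $a\in H^1(C/t^n)$, where $\partial$ is the Bockstein.

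The class $a$ defines a deformation $G_1$ of $\pi^*G$ over $R_1=R[z]/(zt^n,z^2)$. It is equivariant when $z$ has weight one. Hence infinitesimal translation along $\mu_2$ acts on $G_1$ by the Kodaira–Spencer class of $z\,\partial/\partial z$, which is $za$.

Consider the square-zero extension $R[z]/(zt^{2n},z^2t^{2n},z^3)\to R_1$. Modulo $z^2$, the obstruction to extending $G_1$ is $zt^n\partial a$. Its pairing with $za$ is $z^2t^n\langle a,\partial a\rangle$.

By the duality used in Lemma 5.2, this pairing is a component of the obstruction to extending $\det\Phi(G_1)$. That obstruction vanishes, because $\mathrm{Pic}(\hat A_0)$ is smooth.

*Step 2: $\mathsf s-\Delta$ is additive.* Degenerating a triangle to a direct sum and using Serre duality, we see that $\mathsf s$ descends to $K_0(A')$ modulo $2$, with
$$\mathsf s(G+G')\equiv\mathsf s(G)+\mathsf s(G')+\chi(G,G').$$
The same rule holds for $\Delta\equiv rv_3+v_1v_2$. So $\mathsf s-\Delta$ is a homomorphism $K_0(A')\to\mathbb Z/2$. It kills every degree zero line bundle on a translate of an abelian subvariety, since there $\Delta=0$ and $\mathsf s\in\{0,4\}$.

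*Step 3: these classes generate $K_0(A')/2$.* Frobenius gives $A'\cong A_0$, a cube of an elliptic curve. So abelian surfaces generate $\mathrm{NS}(A')$, and elliptic curves generate $\mathrm{NS}(\hat A')$. By the dimension filtration, it remains to show that the group of numerically trivial one-cycles on $A'$ is $2$-divisible.

This group is torsion, by Soulé's theorem on products of curves over finite fields [So]. By Gros and Suwa [GS], the $2$-primary torsion of $\mathrm{CH}^2(A')$ injects into $\varinjlim H^1(A',W_n\Omega^2_{\log})$. Since $A'$ is ordinary and $h^{2,1}=9$, this limit is $(\mathbb Q_2/\mathbb Z_2)^9$.

The elliptic curve has complex multiplication. So the rational Chow motive $h^3(A')$ contains nine copies of its $h^1(-1)$. The torsion of $\mathrm{CH}^2(A')$ therefore contains a copy of $(\mathbb Q_2/\mathbb Z_2)^9$. This copy must be the whole $2$-primary part, which is thus divisible. ∎

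## 6. The formula and existence of sheaves.

**Theorem 6.1.** *Let $v$ be an integral Hodge class on a complex abelian threefold $A$, with $\Delta(v)>0$ and $r\neq0$. If $v$ is positive, then (1.1) holds. Otherwise $\mathrm{DT}(A,v)=0$.*

A class of rank zero acquires nonzero rank under $\Psi_\zeta$ for a general $\zeta\in\mathrm{NS}(\hat A)$. By Theorem 2.1, all invariants with $\Delta>0$ are thereby determined.

*Proof.* If the nondegenerate class $\beta_v$ is not ample, then $\beta_v\cdot h<0$ for some polarization $h$. The moduli space for $h$ is then empty by Bogomolov's inequality.

For positive classes we prove $f=F$ by induction on $\Delta$. Both functions are $\Gamma$-invariant. The normal forms of Lemma 3.4 are positive classes on the cube of any elliptic curve, so Theorem 5.1 applies to them at every prime.

If $p\mid v$, take $y$ primitive. Then $v+y$ is not divisible by $p$, and nothing changes at other primes. So we may assume $v=(1,0,-\beta,-n)$.

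Write $\beta=\sum d_i\,e_i\wedge f_i$ over $\mathbb Z_p$, with $e_i\in T_c$, $f_i\in T_e$ and $d_1\mid d_2\mid d_3$. Take $y=e_2\wedge e_3$. It equals $\kappa v$ for some $\kappa\in\mathfrak n\otimes\mathbb Q_p$, and $e^\kappa\in\mathrm{SL}_6(\mathbb Q_p)$. So $v+y$ is represented by a class $(1,0,-\tilde\beta,-n)$. The type of $\tilde\beta$ is $(1,d_1,d_2d_3)$ at $p$, and it is unchanged elsewhere.

Doing this twice at each prime dividing $d_2$ reduces us to type $(1,1,d)$. There (1.2) gives $N_k=0$ for $k>1$, so $F=\mathsf a(4d-n^2)$. This equals $f$ by the theorem of Oberdieck and Shen [OS1, OS2]; see also [HP, Theorem 20.4]. ∎

**Corollary 6.2.** *Let $v$ be an integral Hodge class with $r>0$ and $\Delta(v)>0$. There is a Gieseker semistable sheaf of class $v$ for every polarization if and only if $\beta_v$ is ample.*

*Proof.* We must show that $F(v)\neq0$. We have $N_1=1$ and $N_k\ge0$. The sign of $\mathsf a(m)$ is $(-1)^m$, and
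$$\sum_m|\mathsf a(m)|q^{m+1}=\sum_{n\in\mathbb Z}q^{n^2}\prod_{n\ge1}(1-q^{4n})^{-6}.$$
A term of (1.1) has sign opposite to the first term only if $k=2^jk'$, with $j\ge1$ and with $k'$ and $m=\Delta/k^2$ odd. We show that it is smaller in absolute value than the term $k'$.

The bound $n_k\le\sigma_3(k^2)$ gives $2^{-j}N_{2^j}<42^j$. If $(j,m)=(1,3)$, then $2\nmid v$, so $N_2\le9$, while $\mathsf a(12)=26\,|\mathsf a(3)|$. In all other cases we claim that $\mathsf a(4^jm)\ge42^j|\mathsf a(m)|$.

Let $p_6$ count six-coloured partitions, and put $s=\lfloor(m+1)/4\rfloor$. Then $|\mathsf a(m)|\le2\sum_{i\le s}p_6(i)$ and $\mathsf a(4m)\ge2p_6(m)$. Suppose $m\ge12$. A partition of $i\le s$ extends to a partition of $m$ by adding one part, or by adding two distinct parts of which the smaller is $s+1$. This gives $6+36$ extensions, each of which determines the original partition. Hence $\mathsf a(4m)\ge42|\mathsf a(m)|$ for $m\ge12$.

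The cases $m=3,7,11$ follow from $|\mathsf a(m)|=8,39,152$, together with $\mathsf a(28)=14592$ and $\mathsf a(48)\ge\mathsf a(44)\ge\mathsf a(36)=85500$. ∎
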